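# Hydrodynamics for boundary driven generalized exclusion without known invariant measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study symmetric nearest-neighbour exclusion in dimension one with at most $K$ particles per site. A particle jumps from a site holding $n$ particles to a neighbouring site holding $m$ particles at rate $b(n,m)$. The rates are arbitrary in a fixed neighbourhood of $n(K-m)/K$. For $K\ge3$ such a dynamics is generically non-gradient and non-reversible, and its invariant measures are not known. For the system in contact with reservoirs we prove the hydrodynamic limit in the diffusive time scale, the hydrostatic limit and Fick's law. The limit is a non-linear heat equation with Dirichlet boundary conditions. These results follow from a microscopic Fick's law with a polynomial error, valid for every initial configuration.

## 1 Introduction

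Generalized exclusion processes belong to the class of misanthrope processes of Cocozza-Thivent [5]. The choice $b(n,m)=n(K-m)/K$ is the partial exclusion process. It is reversible for binomial product measures, and its density follows the heat equation. The choice $b(n,m)=\mathbf 1_{\{n>0,\,m<K\}}$ is again reversible for product measures, but it is not of gradient type. Kipnis, Landim and Olla obtained its hydrodynamic limit and Fick's law [11, 12] by Varadhan's non-gradient method [15]. For gradient lattice gases, hydrostatics and Fick's law go back to [6].

Product invariant measures exist only under algebraic conditions on the rates [5, 7], and an arbitrarily small change of $b$ can violate them. The entropy method [10] and the non-gradient method both start from a known family of invariant measures. So do the extension to non-reversible mean-zero exclusion [18] and the quantitative theory of [8]. In the Euler scale, attractive systems can be treated without explicit invariant measures [2]. For symmetric rates, however, the flux vanishes and nothing moves in that scale.

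Gonçalves, Misturini and Occelli [9] derived the hydrodynamics of the ABC model with reservoirs, whose stationary state is non-reversible and not explicit. Their bulk rates are within $O(1/N)$ of stirring, so the Dirichlet form estimates relative to a product measure hold up to an error of order $1/N$. For a perturbation of fixed size, that error is of order $N$. Among the problems they leave open are the hydrostatic limit and models with several particles per site.

Here we treat perturbations of fixed size, for one conserved quantity. We prove the hydrodynamic limit, the hydrostatic limit and Fick's law for all rates in a neighbourhood of partial exclusion that does not depend on $N$. We know of no earlier diffusive hydrodynamic limit for a one-dimensional non-gradient lattice gas whose bulk invariant measures are unknown.

The proof is an induction on scales. Suppose that second class particles have a small drift up to some scale. Then, up to that scale, the profile becomes regular and microscopic details are forgotten. Reflection symmetry then forces the current to be close to a gradient, and this bounds the drift at a larger scale.

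Several ingredients come from elsewhere. Controlling a drift by symmetry and renormalization is the scheme of Bricmont and Kupiainen [3] and of Sznitman and Zeitouni [14] for motion in a random environment; see [4] for conservative coupled maps. In our case the environment is the particle system itself, and its mixing has to be proved within the induction. Writing the current as a gradient plus a fluctuation is Varadhan's idea. Lemma 6.5 combines coupling by change of measure [1] with the use of the area between ordered interfaces [13, 17]. Lemma 6.6 uses Lindeberg's replacement method.

We use both the smallness of the perturbation and the monotonicity that it implies. Large perturbations remain open, as do systems with several conserved species.

The paper is organized as follows. Section 2 contains the model and the results, and Section 3 explains the mechanism. Sections 4 and 5 deduce the macroscopic theorems from estimates on $\mathbb Z$. Those estimates are proved in Section 6. Appendix A treats uniqueness of weak solutions.

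## 2 Generalized exclusion with reservoirs

Fix $K\ge1$. Let $b:\{0,\dots,K\}^2\to[0,\infty)$ satisfy
$$b(0,\cdot)=b(\cdot,K)=0,\qquad \Big|b(n,m)-\frac{n(K-m)}K\Big|\le\varepsilon .\tag{2.1}$$
The process on $\{0,\dots,K\}^{\mathbb Z}$ has generator
$$\mathcal Lf(\eta)=\sum_{|x-y|=1}b(\eta(x),\eta(y))\,[f(\eta-e_x+e_y)-f(\eta)],$$
where $e_x$ is the configuration with a single particle at $x$. We write $P_t$ for its semigroup and $\nabla g(x)=g(x+1)-g(x)$, and we set
$$m_t(x)=m_t(x;\eta)=\mathbb E_\eta[\eta_t(x)],\qquad v_x=b(\eta(x+1),\eta(x))-b(\eta(x),\eta(x+1)).$$
Thus $-v_x$ is the current from $x$ to $x+1$, and $\mathcal L\eta(x)=v_x-v_{x-1}$.

The open system lives on $\Omega_N=\{0,\dots,K\}^{\{1,\dots,N-1\}}$ and has the same bulk jumps. Fix $\lambda_\pm>0$ and $r_\pm\in[0,K]$. At site $1$ a particle is injected at rate $\lambda_-r_-(K-\eta(1))/K$ and removed at rate $\lambda_-(K-r_-)\eta(1)/K$. At site $N-1$ the same happens with $\lambda_+,r_+$. We call this generator $\mathcal L_N$.

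### 2.1 Hydrodynamic equation

**Definition 2.1.** Let $\Phi\in C^1([0,K])$ and $\rho_\pm\in[0,K]$. A measurable $\rho:[0,T]\times[0,1]\to[0,K]$ is a weak solution of
$$\partial_t\rho=\partial_u^2\Phi(\rho),\qquad \rho_t(0)=\rho_-,\quad\rho_t(1)=\rho_+,\qquad\rho_0=\mathfrak g,\tag{2.2}$$
if, for all $t\le T$ and all $\phi\in C^2([0,1])$ with $\phi(0)=\phi(1)=0$,
$$\langle\rho_t,\phi\rangle-\langle\mathfrak g,\phi\rangle=\int_0^t\langle\Phi(\rho_s),\phi''\rangle\,ds+t\,\big[\Phi(\rho_-)\phi'(0)-\Phi(\rho_+)\phi'(1)\big].\tag{2.3}$$

### 2.2 Hydrodynamic limit

There is $\varepsilon_0=\varepsilon_0(K)>0$ such that the next three theorems hold for all rates satisfying (2.1) with $\varepsilon\le\varepsilon_0$.

**Theorem 2.2 (Microscopic Fick's law).** *There is $\Phi\in C^1([0,K])$, with Hölder continuous derivative $D=\Phi'\in[\frac12,\frac32]$, such that for every configuration $\eta$ on $\mathbb Z$, every $x$ and every $t\ge1$,*
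$$\big|P_tv_x(\eta)-\big[\Phi(m_t(x+1))-\Phi(m_t(x))\big]\big|\le C\,t^{-\frac12-\frac1{50}}.$$

Let $\pi^N(\eta)=N^{-1}\sum_x\eta(x)\delta_{x/N}$. Let $\pi^N_t$ be the empirical measure of the process with generator $N^2\mathcal L_N$.

**Theorem 2.3 (Hydrodynamic limit).** *There are densities $\rho_\pm\in[0,K]$, each depending only on $b$ and on the corresponding reservoir, with the following property. If $\pi_0^N\to\mathfrak g(u)du$ in probability for a measurable $\mathfrak g:[0,1]\to[0,K]$, then $\pi^N_t\to\rho_t(u)du$ in probability for every $t\le T$. Here $\rho$ is the unique weak solution of (2.2).*

**Theorem 2.4 (Hydrostatics and Fick's law).** *Let $\mu_N^{ss}$ be stationary for $\mathcal L_N$, and define $\bar\rho$ by $\Phi(\bar\rho(u))=(1-u)\Phi(\rho_-)+u\Phi(\rho_+)$. Under $\mu^{ss}_N$ we have $\pi^N\to\bar\rho(u)du$ in probability. The stationary current $J_N=-\mu_N^{ss}(v_x)$ satisfies*
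$$\lim_{N\to\infty}NJ_N=\Phi(\rho_-)-\Phi(\rho_+)=-D(\bar\rho(u))\,\bar\rho\,'(u).$$

**Remark 2.5.** Let $K\ge3$. Kolmogorov's criterion on the cycle $(3,1,0)\to(2,2,0)\to(2,1,1)\to(3,0,1)\to(3,1,0)$ shows that reversibility requires
$$b(3,1)\,b(2,0)\,b(1,2)=b(3,0)\,b(2,2)\,b(1,1).$$
The gradient condition requires $b(2,1)-b(1,2)=b(2,0)-b(1,0)$. Both identities fail on an open dense subset of the rates (2.1). The proof gives $D(0)=b(1,0)$ and $D(K)=b(K,K-1)$, so (2.2) is generically non-linear.

## 3 Heuristics for the hydrodynamic equation

The reflection $\eta(x)\mapsto\eta(1-x)$ preserves the dynamics and changes the sign of $v_0$. We call a function *odd* if it changes sign under this reflection.

Consider a bounded odd function of a region of size $\ell$, and run the dynamics for a time $(M\ell)^2$. The result should depend on the initial state only through the local Taylor coefficients of the smoothed density. Measured against the fluctuations at scale $\ell$, the deviation of the density has size $M^{-1/2}$, its gradient $M^{-3/2}$, and its second derivative $M^{-5/2}$. The only odd monomials larger than $M^{-5/2}$ are $\nabla\rho$ and $\rho\nabla\rho$, and both are gradients. So the non-gradient part of the current should contract by $M^{-5/2}$, while the Fick term contracts only by $M^{-3/2}$.

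Section 6 makes this rigorous. It proves Theorem 2.2 together with the following estimates.

**Proposition 3.1.** *Uniformly in the configurations:*

* *(a) Let $|F|\le1$ depend only on an interval $I$, and let $\eta,\eta'$ agree within distance $L^{1.001}$ of $I$. Then $|P_sF(\eta)-P_sF(\eta')|\le C_pL^{-p}$ for all $s\le L^2$ and all $p$.*
* *(b) For $t\ge1$, $|P_tv_x|\le Ct^{-0.499}$.*
* *(c) If $\eta'=\eta+e_y-e_{y+1}$, then $m_t(x;\eta')-m_t(x;\eta)=k(x)-k(x-1)$, where $0\le k\le Ct^{-1/2}$ and $\sum_xk(x)\le2$.*
* *(d) If $L\le L'\le2L$ and $t=L^{2.02}$, then $\mathbb E_\eta|m_{L^2}(0;\eta_t)-m_{L'^2}(0;\eta_t)|\le CL^{-1/200}$.*

In Sections 4 and 5 we extend $\eta\in\Omega_N$ by zero and work with the corrected densities
$$w_L(x)=m_{L^2}(x;\eta),\qquad w=w_{N^{0.98}}.$$
At macroscopic distance from the boundary, (a) allows us to replace $\mathcal L_Nw(x)$ by $\mathcal Lw(x)$, up to any power of $1/N$. By Theorem 2.2,
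$$\mathcal Lw(x)=j(x)-j(x-1),\qquad j(x)=\nabla\Phi(w)(x)+O(N^{-1.01}).\tag{3.1}$$
So $w$ evolves like the density of a gradient system. Integrating (b) in time gives
$$w(x)-\eta(x)=i(x)-i(x-1),\qquad |i|\le CN^{0.99}.\tag{3.2}$$
So $w$ and $\eta$ have the same macroscopic averages.

## 4 Tightness

**Proposition 4.1.** *For any initial laws, $(\pi^N_\cdot)_N$ is tight in the Skorohod space of measure-valued paths. Its limit points are concentrated on continuous paths $\rho_t(u)du$ with $0\le\rho\le K$.*

*Proof.* Since $\eta\le K$, it is enough to test against $\phi\in C_c^\infty(0,1)$. Put $Y=N^{-1}\sum_x\phi(x/N)w(x)$. By (3.2), $Y-\langle\pi^N,\phi\rangle\to0$ uniformly. Dynkin's formula and (3.1) give
$$Y_t-Y_0=\int_0^t\frac1N\sum_x\phi''(\tfrac xN)\,\Phi(w(x;\eta_s))\,ds+\mathcal M_t+o(1),\tag{4.1}$$
where $\mathcal M$ is a martingale. By Proposition 3.1(a),(c), each jump changes $Y$ by $O(N^{-2})$. The total jump rate is $O(N^3)$, so $\mathbb E\mathcal M_T^2=O(1/N)$. The integrand in (4.1) is bounded, and the claim follows from Doob's inequality. ∎

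## 5 Characterization of limit points

### 5.1 The bulk

Let $0\le\psi\in C_c^\infty(0,1)$ and $1\le z\le\epsilon N$, with $\epsilon$ small. Set
$$B(x)=\frac1N\sum_{y=x+1}^{x+z}w(y),\qquad Q=\frac1N\sum_x\psi(\tfrac xN)B(x)^2 .$$
By Proposition 3.1(a),(c), the terms of $N^2\mathcal L_NQ$ that are quadratic in the jumps add up to $O(N^{-0.98})$. For the remaining terms we use (3.1), a summation by parts, $|B|\le K\epsilon$ and $\Phi'\ge\frac12$. This gives
$$N^2\mathcal L_NQ\le-\frac1N\sum_x\psi(\tfrac xN)\,|w(x+z)-w(x)|^2+C\epsilon+o(1).$$
Since $Q\le C\epsilon^2$, the expected time integral of this average is at most $C\epsilon+o(1)$.

Inside space-time averages we may therefore replace $\Phi(w(x))$ by $\Phi$ of the average of $w$ over $\epsilon N$ sites. By (3.2) we may use the average of $\eta$ instead. Hence, along a convergent subsequence and jointly with $\pi^N$,
$$\int_0^t\frac1N\sum_xk(\tfrac xN)\,\Phi(w(x;\eta_s))\,ds\ \Longrightarrow\ \int_0^t\langle\Phi(\rho_s),k\rangle\,ds,\qquad k\in C_c(0,1).\tag{5.1}$$
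With (4.1), this proves (2.3) for compactly supported $\phi$.

### 5.2 The boundary

Let $d_x$ be the largest power of $2$ not exceeding $\min(x,N-x)$. Put $L_x=d_x^{0.98}$ and $\Gamma_\mu(x)=\mu(\Phi(w_{L_x}(x)))$.

**Lemma 5.1.** *Let $\mu$ be a probability on $\Omega_N$ with $|\mu(\mathcal L_NF)|\le2\|F\|_\infty/S$ for all $F$. There is $c>0$ such that, for $d\le x<y\le N-d$,*
$$\Big|\Gamma_\mu(y)-\Gamma_\mu(x)-\sum_{z=x}^{y-1}\mu(v_z)\Big|\le Cd^{-c}+CN^{1.99}/S.$$
*The same bound, without the last term, holds for stationary measures of the half-line system with one reservoir.*

*Proof.* For $\tau=L_z^2$ we have $P_\tau v_z-v_z=\mathcal L\int_0^\tau P_sv_z\,ds$. Proposition 3.1(a),(b) and Theorem 2.2 give
$$\mu(v_z)=\mu\big(\nabla\Phi(w_{L_z})(z)\big)+O(d_z^{-1.01}+N^{0.99}/S).$$
The sum over $z$ telescopes, except at the $O(\log N)$ sites where $L_z$ changes. At such a site let $L<L'$ be the two values, $F=|w_L(z)-w_{L'}(z)|$ and $t=L^{2.02}$. Then $F=P_tF-\mathcal L\int_0^tP_sF\,ds$. So Proposition 3.1(a),(d) gives $\mu(F)\le Cd_z^{-c}+CN^{1.98}/S$. Summing the errors proves the lemma. ∎

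**Lemma 5.2.** *The half-line system with the left reservoir has a unique stationary measure $\mu_-$, and $\Gamma_{\mu_-}(x)$ converges as $x\to\infty$.*

*Proof.* For a stationary $\mu$, the mean current does not depend on the bond. Since $\Gamma_\mu$ is bounded, Lemma 5.1 shows that this current vanishes, and then that $\Gamma_\mu(x)$ converges. The net inflow at site $1$ is $\lambda_-(r_--\eta(1))$, so $\mu(\eta(1))=r_-$.

The process is attractive (see Section 6.1). It therefore has a smallest and a largest stationary measure, which we couple so that $\eta\le\eta'$. Equality of the means gives $\eta(1)=\eta'(1)$ a.s. Suppose that $\eta(x)=\eta'(x)$ a.s. By (2.1), $v_x$ is strictly increasing in $\eta(x+1)$, and it has mean zero under both measures. Hence $\eta(x+1)=\eta'(x+1)$ a.s. By induction the two measures coincide. ∎

Define $\rho_-$ by $\Phi(\rho_-)=\lim_x\Gamma_{\mu_-}(x)$, and define $\rho_+$ in the same way.

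*Proof of Theorem 2.3.* Let $\mu$ be the law of the process, started from any configuration, averaged over a macroscopic time $\epsilon\le1$. Lemma 5.1 applies with $S=\epsilon N^2$. Conservation of particles gives $|\mu(v_z)-\mu(v_{z'})|\le CN/S$. Applying the lemma between $N/4$ and $N/2$ then gives $|\mu(v_z)|\le C/(\epsilon N)$ for all $z$.

Every limit point of such measures $\mu$, as $N\to\infty$, is stationary on the half-line, and so equals $\mu_-$. Fix a small $a>0$ and apply Lemma 5.1 between $d$ and $x\in[aN,2aN]$. Let $N\to\infty$ and then $d\to\infty$. We obtain
$$|\mu(\Phi(w(x)))-\Phi(\rho_-)|\le Ca/\epsilon+o(1),$$
uniformly in $x$ and in the initial configuration. Here we passed from $L_x$ to $N^{0.98}$ by finitely many uses of the bound on $\mu(F)$ in the proof of Lemma 5.1.

Cut $[0,t]$ into intervals of length $\epsilon=\sqrt a$. On each one, subtract from the time integral of $\Phi(w(x))$ its conditional mean given the past. The resulting terms are orthogonal, so
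$$\mathbb E\Big|\int_0^t\big[\Phi(w(x;\eta_s))-\Phi(\rho_-)\big]ds\Big|\le C(\sqrt\epsilon+a/\epsilon)+o(1)\le Ca^{1/4}+o(1).\tag{5.2}$$

Let $\phi$ be as in Definition 2.1. Let $\vartheta_a$ be a standard cutoff, equal to $0$ outside $[a,1-a]$ and to $1$ on $[2a,1-2a]$. On $[a,2a]$ the function $(\phi\vartheta_a)''$ is $O(1/a)$ and has integral $\phi'(2a)$. Apply (2.3) to $\phi\vartheta_a$, use (5.1) and (5.2) at both ends, and let $a\to0$. This gives (2.3) for $\phi$. So every limit point is concentrated on weak solutions, and Appendix A concludes the proof. ∎

*Proof of Theorem 2.4.* The previous argument does not need the initial profile to be deterministic. Starting from $\mu_N^{ss}$, every limit point is therefore a time-stationary law on weak solutions. By Appendix A, weak solutions converge to $\bar\rho$ uniformly in the initial profile. Hence $\rho_0=\bar\rho$ a.s.

Lemma 5.1 with $S=\infty$ gives
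$$(N-2d)J_N=\Gamma_{\mu_N^{ss}}(d)-\Gamma_{\mu_N^{ss}}(N-d)+O(d^{-c}).$$
Let $N\to\infty$, using Lemma 5.2, and then $d\to\infty$. ∎

## 6 Replacement lemmas and regularity estimates

From now on we work on $\mathbb Z$. We fix small absolute constants $\delta\ll\alpha\ll\kappa$, choosing first $\kappa$, then $\alpha$, then $\delta$. Constants $C,c$ in exponents are absolute. Other constants may depend on $K,\delta,\alpha,\kappa$, but never on $\varepsilon$, the density or the configuration.

Given a large scale $L$, a quantity is *negligible* if it is $O(L^{-p})$ for every $p$. An event holds *w.h.p.* if its complement has negligible probability. We write
$$A\prec B\quad\text{if}\quad A\le CL^{C\delta}B+\text{a negligible term}.$$
The rates are bounded. So sites farther than $L^3$ have negligible total influence during a time $O(L^2)$, and w.h.p. a bond sees at most $L^\delta$ jumps per unit time. In particular, the w.h.p. estimates below hold simultaneously for all relevant sites and times.

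### 6.1 Heights and second class particles

We encode $\eta$ by an integer height function $h$ with $\eta(x)=h(x)-h(x-1)$. The height $h(x)$ flips up at rate $c_x^+=b(\eta(x+1),\eta(x))$ and down at rate $c_x^-=b(\eta(x),\eta(x+1))$. Thus $\mathcal Lh(x)=v_x$. We put $H_t(x;h)=\mathbb E_h[h_t(x)]$. The reflection of Section 3 is $h\mapsto-h(-\,\cdot)$.

All copies of the process are run under the basic coupling. Each oriented bond carries Poisson marks with a uniform level, and a copy jumps when the level is below its rate. For small $\varepsilon$, $b$ is non-decreasing in its first variable and non-increasing in its second. So the coupling preserves both orders, $\eta\le\eta'$ and $h\le h'$. The holes $K-\eta$ evolve with rates that also satisfy (2.1), so every estimate for particles also holds for holes.

Two copies started from $\zeta$ and $\zeta+e_{X_0}$ differ at time $t$ by a *second class particle* $X_t$. It jumps to each neighbour at a rate within $4\varepsilon$ of $1$. We call $X^1,X^2,\dots$ *nested* if their backgrounds satisfy $\zeta^i+e_{X^i}\le\zeta^{i+1}$. Numbering the particles of $\eta$ gives $\eta_t=\sum_ie_{X^i_t}$ with nested $X^i$.

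Let
$$\beta(t)=\sup_{s\le t}\ \sup_{\zeta,X_0}|\mathbb E(X_s-X_0)|\le8\varepsilon t .$$
Our induction hypothesis is
$$\beta(t)\le t^{19/40}\qquad\text{for }1\le t\le L_*^2.\tag{6.1}$$
**In Sections 6.1–6.5 we assume (6.1) and take $L\le L_*$.** No constant depends on $L_*$.

For $0\le s\le L^2$ put
$$r=L^\delta,\qquad R=s+r^2,\qquad g(x)=e^{-|x|^2/4r^2},\qquad G_s^a(x)=R^{-1/2}e^{-x^2/aR}.$$

**Lemma 6.1.** *Let $X=(X^1,\dots,X^k)$ be nested, with $k\le3$. If $\varepsilon$ is small, then:*

* *(i) $\|X_t-X_0\|_p\le C_p\sqrt t\,(\log t)^{C_p}$ for $3\le t\le L_*^2$ and $p\ge2$.*
* *(ii) For a constant $T_\delta$ and $T_\delta\le t\le L_*^2$, $\|\mathbb E(X_t-X_0)^{\otimes2}-2tI\|\le\delta t$.*
* *(iii) $\mathbb P(X_s=z)\prec R^{-k/2}$. For $k=1$,*
$$G^3_s(X_0-z)\prec\mathbb E\,g(X_s-z)\prec G_s^{4.2}(X_0-z).$$

*Proof.* (i) Write $t=n\tau$ with $n=\lceil t^{1/40}\rceil$. The conditional means of the $n$ increments add up to at most $n\beta(\tau)\le C\sqrt t$. By Burkholder's inequality, $\mathsf m(t)=t^{-1/2}\sup\|X_t-X_0\|_p$ satisfies $\mathsf m(t)\le C_p(1+\mathsf m(\tau))$. Iterate $O(\log\log t)$ times.

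(ii) For $t\ge1$ the diagonal entries are $2t+O(\varepsilon t^2)$. Two particles can jump together only when $Z=X^i-X^j$ satisfies $|Z|\le1$.

In that case $Z$ changes at rate at least $1/2K$. If $|Z|=1$, the left particle can jump left alone. If both particles are at $x$, let $(n_i,n_i')=(\zeta^i(x),\zeta^i(x+1))$. The marks from $x$ to $x+1$ that move $X^i$ have level in $(b(n_i,n_i'),b(n_i+1,n_i')]$. Since $n_i\ne n_j$, these intervals differ by a set of length at least $1/K-4\varepsilon$, unless $n_i'=n_j'=K$. In that last case the marks from $x+1$ to $x$ separate the particles.

Dynkin's formula for $\sqrt{1+Z^2}$ now bounds the mean time spent in $\{|Z|\le1\}$ by $C(\sqrt t+\varepsilon t)$. So the supremum $\mathsf e(t)$ of the norm in (ii), divided by $t$, is at most $C(t^{-1/2}+\varepsilon t)$.

The Markov property gives $\mathsf e(2t)\le\mathsf e(t)+C\beta(t)/\sqrt t$ as long as $\mathsf e(t)\le1$. Start from $t\in[T_\delta,2T_\delta]$ and use (6.1), taking $T_\delta$ large and then $\varepsilon$ small.

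(iii) If $s\le r^{39/20}$, then w.h.p. the displacement is below $r^{0.98}$, and the claim is immediate. Otherwise let
$$f_\pm(s,x)=R^{-k(\frac12\mp2\delta)}\exp\Big(-\frac{|x|^2}{4(1\pm2\delta)R}\Big),\qquad y=x/\sqrt R.$$
Direct differentiation gives, for $\|A-I\|\le\delta/2$,
$$\pm\big(\partial_sf_\pm-\operatorname{tr}(A\,\mathrm{Hess}f_\pm)\big)\ge c\delta\,(1+|y|^2)f_\pm/R .$$
Take a time step $\tau\asymp R^{39/40}$. We claim that
$$\pm\,\mathbb Ef_\pm(s-\tau,X_\tau-z)\le\pm f_\pm(s,X_0-z)+\text{negligible}.$$
If $|y|>R^{1/400}$, both sides are negligible by (i). Otherwise, by (i), we may restrict to $|X_\tau-X_0|\le\sqrt\tau R^{1/400}$ and expand to second order, using (ii). We compare the errors with $\tau(1+|y|^2)f_\pm/R$. The drift term has relative size $O(\beta(\tau)\sqrt R/\tau)=O(R^{-1/100})$, and the Taylor remainder has relative size $O(R^{-1/400})$. Both are absorbed by the margin $c\delta$, which proves the claim.

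Iterate down to $s=0$. There $f_-\prec g\prec f_+$, and (iii) follows. ∎

By (i), a second class particle moves w.h.p. by at most $(1+\sqrt s)L^\delta$ up to time $s\le L^2$, and the tails are summable in the distance. Adding the particles of $\eta$ and $\eta'$ one by one to $\eta\wedge\eta'$, we obtain the following.

**Locality.** *If $\eta$ and $\eta'$ agree within distance $(1+\sqrt s)L^\delta$ of an interval, then w.h.p. they agree on that interval up to time $s\le L^2$.*

Now let $h'=h+\mathbf 1_{\{y\}}$ be a height function. Then $h_s'-h_s=\mathbf 1_{[X_s,Y_s)}$, where $X\le Y$ are second class particles in the background $\eta-e_{y+1}$, started at $y$ and $y+1$. They stay together once they meet. Let $\omega_s=\mathbb E(Y_s-X_s)$ be the mean area between the two copies.

**Lemma 6.2.** *If $\varepsilon$ is small, then for times up to $L_*^2$,*
$$\tfrac12\le\omega_s\le2,\qquad\mathbb P(X_s<Y_s)\le Cs^{-1/2},\qquad|\omega_t-\omega_s|\le Cs^{-1/40}\quad(1\le s\le t).$$
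*Moreover, for $s\le L^2$,*
$$\mathbb E\big[g(X_s-z)+g(Y_s-z);\,X_s<Y_s\big]\prec R^{-1/2}G^{4.5}_s(y-z).\tag{6.2}$$

*Proof.* Suppose that $\omega\in[\frac12,2]$ up to a time $s\ge1$, for all initial data. Consider the martingale $\mathcal A_t=\mathbb E[Y_s-X_s\,|\,\mathcal F_t]\ge0$. Before the meeting time $T$, the particle $X$ jumps left at rate at least $\frac12$. Such a jump is a flip of exactly one copy, so it increases $\mathcal A$ by an amount in $[\frac12,2]$.

Hence $\exp(-\lambda\mathcal A_t-c\lambda^2(t\wedge T))$ is a submartingale for $\lambda\le1$. Since $\mathcal A_0\le2$, the choice $\lambda=s^{-1/2}$ gives $\mathbb P(T>s)\le Cs^{-1/2}$. For $t\in[s,2s]$ it follows that
$$|\omega_t-\omega_s|\le2\beta(s)\,\mathbb P(T>s)\le C\min(\varepsilon\sqrt s,\ s^{-1/40}).$$
The sum of the right-hand side over dyadic $s$ tends to $0$ with $\varepsilon$, and $|\omega_s-1|\le16\varepsilon$ for $s\le1$. The first three claims follow by induction on dyadic times.

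For (6.2), stop at time $sL^{-4\delta}$. The two particles are still apart with probability $\prec R^{-1/2}$, and w.h.p. they are within $C\sqrt R$ of $y$. Apply Lemma 6.1(iii) for the remaining time. ∎

### 6.2 Regularity of the profile

Let $\gamma^\rho$ be the law of $x\mapsto\lfloor\rho x+U\rfloor$, with $U$ uniform on $[0,1]$. This law is reflection symmetric and its increments are translation invariant. So at all times it has mean density $\rho$ and zero mean current.

**Lemma 6.3.** *Suppose that $|h(y)-h(0)-\rho y|\le k$ for $|y|\le3L^{1+\delta}$, with $k\ge1$. Let $|F|\le1$ depend only on $\eta$ in $[-n,n]$, with $1\le n\le L$. Then for $s\in[L^2/4,L^2]$,*
$$|P_sF(\eta)-\gamma^\rho(P_sF)|\prec nk/L,\qquad|H_s(0;h)-h(0)|\le Ck .$$

*Proof.* Take $h(0)=0$ and sample $h'$ from $\gamma^\rho$. By locality we may alter both heights outside the window. We do so in such a way that they agree off a finite set and $|h-h'|\le k+1$ everywhere. The second claim then follows from monotonicity. For the first, join $h$ to $h'$ by single flips, at most $k+1$ at each site, and sum (6.2). ∎

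For $\rho\in[0,K]$ put
$$\chi=\min(\rho,K-\rho),\qquad\sigma_d=\sqrt{1+\chi d}.$$
We call $\eta$ *$(\rho,\Lambda)$-flat* on an interval if, for all $x,y$ in that interval,
$$|h(x)-h(y)-\rho(x-y)|\le\Lambda\,\sigma_{|x-y|}.$$
Let $\mathbb F_L(\rho)$ be the set of configurations that are $(\rho,L^\alpha)$-flat on $[-L^{1+2\delta},L^{1+2\delta}]$.

**Lemma 6.4.** *Let $s\in[L^2/4,L^2]$.*

* *(i) For every $\eta$, $|\nabla m_s|\prec1/L$. With $\rho=m_s(0)$, w.h.p. $\eta_s$ is $(\rho,\Lambda)$-flat on $[-L^{2/3},L^{2/3}]$, where $\Lambda\prec1$.*
* *(ii) Let $\eta$ be $(\rho,\Lambda)$-flat on $[-2W,2W]$, where $\Lambda\ge1$ and $3L^{1+\delta}\le W\le L^{1+4\delta}$. Then w.h.p., for $x,y\in[-W,W]$ and $d=|x-y|$,*
$$|h_s(x)-h_s(y)-\rho(x-y)|\prec\sigma_d\big(1+\Lambda\sqrt{d/L}\big).$$

*Proof. Gradient of the mean.* By locality we may assume that there are finitely many particles. The translate $h(\cdot+1)$ is obtained from $h$ by $\eta(y+1)$ flips at each $y$. Put $\bar m=\sum_zg(z-x)m_s(z)$. For $|x'-x|\le r^2$,
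$$|\nabla m_s(x')|\prec\frac1L\sum_y\eta(y)G^5_s(y-x)\le\frac CL\Big(\sum_y\eta(y)G^3_s(y-x)\Big)^{1/2}\prec\frac{\sqrt{\bar m}}L .$$
The first step is (6.2). The second is Cauchy–Schwarz, since $\sum(G_s^5)^2/G_s^3\le C$. The third is the lower bound of Lemma 6.1(iii).

It follows that $\bar m\prec m_s(x)+\sqrt{\bar m}/L$, and hence $\bar m\prec m_s(x)+L^{-2}$. Therefore
$$\big|\nabla\sqrt{m_s+L^{-2}}\,\big|\prec1/L.\tag{6.3}$$

*Concentration.* For an interval $I$, let
$$\mathcal N=\Big(\sum_xg(x)\Big)^{-1}\sum_{z\in I}\sum_xg(x-z)\,\eta(x).$$
This differs from the number of particles in $I$ by $O(r)$. The flip rates at $y$ are at most $C(\eta(y)+\eta(y+1))$. The same three steps bound the carré du champ of $P_t\mathcal N$, for $t\le L^2$, by
$$\prec\frac1{t+r^2}\sum_y\eta(y)\Big(\sum_{z\in I}G_t^5(y-z)\Big)^2\prec\frac{P_t\mathcal N}{t+r^2}.$$
So the martingale $\mathcal M_t=P_{s-t}\mathcal N(\eta_t)$ has jumps at most $1$ and bracket $\prec\sup\mathcal M$.

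Stop it when it deviates from $\mathcal M_0$ by $\lambda\sqrt{1+\mathcal M_0}$. Its bracket is then $\prec\lambda(1+\mathcal M_0)$. Freedman's inequality bounds the probability of a deviation $x$ with bracket at most $V$ by $2e^{-x^2/2(V+x)}$. Taking $\lambda=L^{C\delta}$ with $C$ large, we get w.h.p.
$$\Big|\sum_{z\in I}(\eta_s(z)-m_s(z))\Big|\prec\Big(1+\sum_{z\in I}m_s(z)\Big)^{1/2}.\tag{6.4}$$

*Conclusion.* By exchanging particles and holes we may assume $\rho\le K/2$. In (i), (6.3) gives $|m_s-\rho|\prec L^{-1/3}\sqrt\rho+L^{-2/3}$ on the window. In (ii), Lemma 6.3 gives $|m_s-\rho|\prec\Lambda\sigma_L/L$, and we have $\sigma_Ld/L\prec\sigma_d\sqrt{d/L}$. In both cases (6.4) finishes the proof. ∎

### 6.3 A coupling lemma

The next lemma says that height differences much smaller than the natural fluctuations are forgotten. It applies to every bounded local observable.

**Lemma 6.5.** *Let $W=L^{1+3\delta}$. Suppose that on $[-W,W]$ the height $h$ is $(\rho,L^{2\alpha})$-flat and $|h-h'|\le k$, with $k\ge1$. If $|F|\le1$ depends only on $\eta$ in $[-2L^{1+2\delta},2L^{1+2\delta}]$, then*
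$$|P_{L^2}F(h)-P_{L^2}F(h')|\le CL^{4\alpha}k/\sigma_L .$$

*Proof.* We may assume $k\le\sigma_LL^{-4\alpha}$. After lowering $h'$ by a constant and rounding $k$, we may also assume $0\le h-h'\le2k$ on $[-W,W]$.

Let $\hat h$ be the largest height function that agrees with $h'$ on $[-W/8,W/8]$. By locality we may replace $h'$ by $\min(h,\hat h)$. By flatness, $h$ has at least $2k$ holes in $[W/8,W/4]$ and at least $2k$ particles in $[-W/4,-W/8]$. So now $h'=h$ outside $[-W/4,W/4]$, and $0\le h_s-h'_s\le2k$ everywhere at all times. W.h.p. this difference stays supported in $J=[-W/2,W/2]$ up to time $L^2$.

Put $n=\lceil L^{5\alpha}/\chi\rceil$ and $\theta=knL^{\delta-2}$. Let $\tilde h$ start from $h$ and use the same marks. In addition, let it flip down at rate $\theta c_x^-(\tilde h)$ at every $x\in J$ with $\tilde h(x)>h'(x)$. Then $h'\le\tilde h\le h$. Set
$$\mathcal A_s=\sum_x\big[H_{L^2-s}(x;\tilde h_s)-H_{L^2-s}(x;h_s')\big].$$
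By Lemma 6.2, $\mathcal A_s$ is within a factor $2$ of the area between $\tilde h_s$ and $h_s'$. It is a martingale apart from the extra flips, each of which lowers it by at least $\frac12$. So the mean number of extra flips is at most $2\mathcal A_0\le CkW$.

By Girsanov's formula and $(1+\theta)\log(1+\theta)-\theta\le\theta^2$, the relative entropy of the path law of $\tilde h$ with respect to that of $h$ is at most $\theta$ times this mean number. Pinsker's inequality bounds their total variation distance by
$$C\sqrt{\theta kW}\le CL^{3\alpha}k/\sigma_L.\tag{6.5}$$

It remains to show that $\tilde h$ merges with $h'$. Call a configuration *good* if every $n$ consecutive sites of $J$ contain a particle and a hole. By Lemma 6.4(ii), w.h.p. $h_s$ is good for all $s\in[L^2/2,L^2]$. The same then holds for $\tilde h$, up to the probability (6.5).

Every connected component of $\{\tilde h>h'\}$ contains a site with $c_x^->0$. In a good configuration, so does every stretch of $2n$ sites of $J$. The set $\{\tilde h>h'\}$ has at least $\mathcal A_s/4k$ sites. So, as long as $\tilde h_s$ is good and this set lies in $J$, the drift of $\mathcal A_s$ is at most
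$$-c\,\theta\mathcal A_s/(kn)=-cL^{\delta-2}\mathcal A_s .$$
The final value $\mathcal A_{L^2}$ is a non-negative integer. Therefore $\tilde h_{L^2}=h'_{L^2}$ outside an event of probability at most (6.5) plus a negligible term. ∎

### 6.4 Replacement lemma for odd functions

Put
$$M=L^\kappa,\quad\ell=L/M,\quad\ell_1=L/M^6,\quad\ell_0=L^{0.95},\quad t_1=L^2/2,\quad t_2=L^2-2\ell^2 .$$
In this subsection we assume that $\chi L\ge L^{0.07}$, so that $\chi\ell_0\ge L^{0.02}$. We also assume that some $D\in[\frac12,\frac32]$ satisfies
$$|P_{\ell_0^2}(v_0-D\nabla\eta(0))|\le\sigma_{\ell_0}\ell_0^{-9/4}\quad\text{on }\mathbb F_{\ell_0}(\rho).\tag{6.6}$$
Let $p_s$ be the kernel of $e^{sD\Delta}$ on $\mathbb Z$, and define
$$t_3=t_2-t_1+\ell_1^2,\qquad A(x)=p_{t_3}*\eta(x)-\rho .$$

**Lemma 6.6.** *Let $F$ be odd, with $|F|\le1$, depending only on $\eta$ in $[-2\ell^{1+2\delta},2\ell^{1+2\delta}]$. There are numbers $|c_1|\prec\ell^2/\sigma_\ell$ and $|c_2|\prec\ell^3/\sigma_\ell^2$ such that, on $\mathbb F_L(\rho)$,*
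$$\big|P_{L^2-\ell^2}F-P_{t_1}\big[\nabla(c_1A+c_2A^2)(0)\big]\big|\le CL^{C\alpha}M^{-5/2}.$$

*Proof.* Start from $\eta\in\mathbb F_L(\rho)$. By Lemma 6.4(ii), w.h.p., for $s\in[L^2/4,L^2]$, $|x|,|y|\le L^{1+2\delta}/2$ and $d=|x-y|$,
$$|h_s(x)-h_s(y)-\rho(x-y)|\prec\begin{cases}\sigma_d,&d\le L/\sqrt M,\\ L^\alpha\sigma_L,&\text{for all }d.\end{cases}\tag{6.7}$$
In particular, at time $t_1$ and for $|x|\le L$,
$$|\nabla^jA(x)|\prec L^\alpha\sigma_LL^{-1-j},\qquad0\le j\le3.\tag{6.8}$$
An error is called *admissible* if it is $O(L^{C\alpha}M^{-5/2})$.

*Step 1: reduction to a Lipschitz function of few variables.* Let $W=\ell^{1+3\delta}$. Apply Lemma 6.5 at scale $\ell$ to the heights that are $(\rho,\ell^{2\alpha})$-flat on $[-W,W]$. On this set, up to a negligible error, $P_{\ell^2}F$ is Lipschitz for the seminorm $\max_{|x|\le W}|h(x)-h(0)|$, with constant $C\ell^{4\alpha}/\sigma_\ell$. Extend it to all real profiles by McShane's formula, truncate at $\pm1$, and take the odd part.

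Take a symmetric grid of spacing $\lfloor\ell_1\rfloor$ covering $[-W,W]$. It has at most $M^6$ points. Let $\hat F(h)$ be the extension evaluated at the linear interpolation of the grid values of $h$. Then $\hat F$ is odd, bounded by $1$, and Lipschitz in those values with constant $C\ell^{4\alpha}/\sigma_\ell$.

Put $V_s=H_{\ell_0^2}(\cdot\,;h_s)$. By (6.7) and Lemma 6.3, $|V_s-h_s|\prec\sigma_{\ell_0}$. By (6.7), smoothing and interpolating at scale $\ell_1$ change $h_{t_2}$ by $\prec\sigma_{\ell_1}\le C\sigma_\ell M^{-5/2}$. So, up to an admissible error,
$$P_{L^2-\ell^2}F(\eta)=\mathbb E\,\hat F(p_{\ell_1^2}*V_{t_2}).$$

*Step 2: a linear equation.* By (6.6) and (6.7), w.h.p. the drift of $V_s(x)$ is $D\Delta V_s(x)+O(\sigma_{\ell_0}\ell_0^{-9/4})$ for $|x|\le L^{1+2\delta}/4$.

A flip at $y$ changes $V$ by a function of one sign. This function is concentrated within distance $\prec\ell_0$ of $y$, and its total mass is $\pm\omega_y^\pm$. Here $\omega_y^\pm(\eta)\in[\frac12,2]$ is the mean area of Lemma 6.2 at time $\ell_0^2$. Let $\mathcal M(y)$ be the compensated sum of the jumps $\pm\omega^\pm_y$. These martingales are orthogonal, and their brackets grow at rate
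$$q_y=c_y^+(\omega_y^+)^2+c_y^-(\omega_y^-)^2 .$$
The rates $c_y^\pm$ are bounded by a constant times the number of particles on the bond, and also by a constant times the number of holes. So by (6.7) the average of $q_y$ over $\ell_0$ consecutive sites is $\prec\chi$.

Duhamel's formula gives, at each grid point,
$$p_{\ell_1^2}*V_{t_2}=p_{t_3}*h_{t_1}+Z_{t_2}+\mathrm{err},\qquad Z_t(x)=\sum_y\int_{t_1}^{t}p_{t_2-s+\ell_1^2}(x-y)\,d\mathcal M_s(y).$$
There are three sources of error: the replacement of $V_{t_1}$ by $h_{t_1}$, the error in the drift, and moving the mass of each jump to $y$. The third is a martingale with variance $\prec\chi\ell_0^2\int_{\ell_1^2}^\infty s^{-3/2}ds$. Hence
$$\mathbb E|\mathrm{err}|\prec\sigma_{\ell_0}+L^2\sigma_{\ell_0}\ell_0^{-9/4}+(\chi\ell_0^2/\ell_1)^{1/2}\le C\sigma_LL^{-1/50}.$$
Its effect on $\mathbb E\hat F$ is admissible when $\kappa$ is small.

*Step 3: the bracket.* Let $q_y'$ be defined like $q_y$, but with the mean areas taken at time $s_0=L^{0.005}$. By Lemma 6.2, $q_y=q_y'(1+O(s_0^{-1/40}))$. Up to a negligible error, $q_y'$ depends only on sites within distance $s_0$ of $y$.

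Put $\bar q=\gamma^\rho(P_{\ell_0^2}q'_0)\le C\chi$. Lemma 6.3 at scale $\ell_0$ and (6.7) give, w.h.p. for $|y|\le L^{1+2\delta}/4$,
$$|P_{\ell_0^2}q_y(\eta_s)-\bar q|\prec s_0\sigma_{\ell_0}/\ell_0+\chi s_0^{-1/40}\le C\chi L^{-c}.\tag{6.9}$$
We also have $\chi\prec\bar q$. Indeed, start from $\gamma^\rho$. By Lemma 6.4(ii), an interval of length $L^{C\delta}/\chi$ contains w.h.p. a site that can flip at time $\ell_0^2$. Translation invariance gives the bound.

*Step 4: Gaussian replacement.* Define $\mathcal Z$ like $Z$, with $\sqrt{\bar q}\,dB_s(y)$ in place of $d\mathcal M_s(y)$, for independent Brownian motions $B(y)$. Mollify $\hat F$ at scale $\sigma_LM^{-3}$. This costs an admissible error and yields a function $\tilde F$ whose derivatives of order $j\le3$ are at most $CM^C\sigma_L^{-j}$.

Condition on $h_{t_1}$, and put
$$\Psi_s(z)=\mathbb E\,\tilde F(p_{t_3}*h_{t_1}+z+\mathcal Z_{t_2}-\mathcal Z_s).$$
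Let $\psi_s(y)$ be the vector of grid values of $p_{t_2-s+\ell_1^2}(\cdot-y)$. The jumps of each coordinate of $Z$ are $O(1/\ell_1)$. So, by Itô's formula, the cost of replacing $Z$ by $\mathcal Z$ is
$$\frac12\,\mathbb E\int_{t_1}^{t_2}\sum_y(q_y(\eta_s)-\bar q)\,\mathrm{Hess}\,\Psi_s(Z_s)[\psi_s(y),\psi_s(y)]\,ds+O(M^C/\ell_1).$$

W.h.p. $\sum_y(q_y+\bar q)|\psi_s(y)|^2\le M^C\sigma_L^2/L^2$. This implies $\mathbb E|Z_s-Z_{s-\ell_0^2}|\le M^C\sigma_L\ell_0/L$. At a cost $M^C\ell_0/L$ we may therefore discard $s\le t_1+\ell_0^2$ and replace $Z_s$ by $Z_{s-\ell_0^2}$. Now condition at time $s-\ell_0^2$ and use (6.9). The total is $O(M^CL^{-c})$, which is admissible for small $\kappa$. Up to an admissible error we have shown that
$$P_{L^2-\ell^2}F(\eta)=\mathbb E\,\hat F(p_{t_3}*h_{t_1}+\mathcal Z_{t_2}).$$

*Step 5: symmetry.* Put $a_1=\frac12(A(0)+A(1))$ and $a_2=\nabla A(0)$, evaluated at time $t_1$. By (6.8), on the grid,
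$$p_{t_3}*h_{t_1}(x)=\text{const}+(\rho+a_1)x+\tfrac12a_2x^2+O(L^{C\alpha}\sigma_\ell M^{-5/2}).$$

Let $W'=WL^\delta$. Let $\vartheta$ be a smooth even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $j=1,2$ put
$$\varphi_j(s,x)=\frac{x^j}{j}\,\vartheta(x/W')\,\vartheta(s/W'^2),\qquad k_j=-(\partial_s+D\Delta)\varphi_j .$$
Then $\int_0^{t_2-t_1}p_s*k_j(s)\,ds=\varphi_j(0,\cdot)$. So $\tilde\varphi_j=p_{\ell_1^2}*\varphi_j(0,\cdot)$ is a Cameron–Martin direction of $\mathcal Z_{t_2}$, with squared norm at most
$$\bar q^{-1}\int\sum_xk_j^2\,ds\prec\ell^{2j-1}/\chi\le C(\ell^j/\sigma_\ell)^2.$$
On the grid, $\tilde\varphi_j$ equals $x^j/j$ plus a constant, up to a negligible error.

By the Cameron–Martin formula and $|\hat F|\le1$, the function
$$\mathcal G(\hat a_1,\hat a_2)=\mathbb E\,\hat F(\rho x+a_1\tilde\varphi_1+a_2\tilde\varphi_2+\mathcal Z_{t_2}),\qquad\hat a_j=a_j\ell^j/\sigma_\ell,$$
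has derivatives $\prec1$ up to order three.

The reflection $h\mapsto-h(-\,\cdot)$ fixes $\rho x$, $\tilde\varphi_1$ and the law of $\mathcal Z_{t_2}$. It changes the sign of $\tilde\varphi_2$ and of $\hat F$. So $\mathcal G$ is odd in $\hat a_2$, and
$$\big|\mathcal G-\partial_2\mathcal G(0)\,\hat a_2-\partial_1\partial_2\mathcal G(0)\,\hat a_1\hat a_2\big|\prec\hat a_1^2|\hat a_2|+|\hat a_2|^3 .$$
By (6.8), $|\hat a_1|\prec L^\alpha M^{-1/2}$ and $|\hat a_2|\prec L^\alpha M^{-3/2}$, so the right-hand side is admissible. Finally $a_2=\nabla A(0)$ and $a_1a_2=\frac12\nabla(A^2)(0)$. ∎

### 6.5 Replacement lemma for the current

For a function $f$ of the configuration, write $\nabla f(\eta)=f(\eta(\cdot+1))-f(\eta)$. Call $f$ *even* if it is invariant under $\eta(x)\mapsto\eta(-x)$. In that case $\nabla f$ is odd.

**Proposition 6.7.** *Let $L_0$ be large, and then $\varepsilon$ small. Let $\sqrt{L_0}\le L\le L_*$ and $\rho\in[0,K]$. There is a number $D_L=D_L(\rho)$ with $|D_L-1|\le\frac12-L^{-1/6}$. There is also an even function $f_L=f_L^\rho$, with $|f_L|\le L$, depending only on $[-L^{1+2\delta},L^{1+2\delta}]$. On $\mathbb F_L(\rho)$ they satisfy*
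$$|P_{L^2}(v_0-D_L\nabla\eta(0))|\le\sigma_LL^{-9/4},\tag{6.10}$$
$$|P_{L^2}v_0-\nabla f_L|\le\sigma_LL^{-14/5}.\tag{6.11}$$

*Proof.* To *localize* a function means to evaluate it after emptying all sites outside a symmetric window of the required size. By locality, this has a negligible effect on each function below. We argue by induction on $L$.

*Initial scales.* For $L\le L_0$, take $D_L=1$ and let $f_L$ be the localization of $m_{L^2}(0)$. Since $|v_0-\nabla\eta(0)|\le2\varepsilon$, both bounds hold for small $\varepsilon$.

*Extreme densities.* Let $L>L_0$ and $\chi L<L^{0.07}$, say with $\rho\le K/2$. By locality and flatness we may assume that there are only $n\prec L^\alpha\sigma_L^2$ particles. Write
$$v_0=b(1,0)\nabla\eta(0)+\nabla F_2+F_3,\qquad F_2=b(\eta(0),0)-b(1,0)\eta(0).$$
Here $F_2$ vanishes unless $\eta(0)\ge2$, and $F_3$ vanishes unless $\eta(0)+\eta(1)\ge3$. Lemma 6.1(iii) with $k=3$ gives $|P_{L^2}F_3|\prec n^3L^{-3}$.

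The translate of $\eta$ is reached by $n$ flips. The effect of each flip survives until time $L^2/2$ with probability at most $C/L$. Given the state at that time, $F_2\ne0$ at time $L^2$ with probability $\prec n^2L^{-2}$. So $|P_{L^2}\nabla F_2|\prec n^3L^{-3}$ as well.

Since $n^3L^{-3}\le\sigma_LL^{-2.82}$, we may take $D_L=b(1,0)$ and let $f_L$ be the localization of $D_Lm_{L^2}(0)$. For $\rho>K/2$, the same argument for holes gives $D_L=b(K,K-1)$.

*Remaining densities.* Let $L>L_0$ and $\chi L\ge L^{0.07}$. By induction, (6.6) holds with $D=D_{\ell_0}$, and (6.10) and (6.11) hold at scale $\ell$. The two remainders at scale $\ell$ are odd. We divide each by its bound, localize it, and truncate at $\pm1$. By (6.7), $\eta_{L^2-\ell^2}\in\mathbb F_\ell(\rho)$ w.h.p., so the truncation has a negligible effect. Lemma 6.6 applies to both resulting functions.

For (6.11), let $f_L$ be the localization of
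$$P_{L^2-\ell^2}f_\ell+\sigma_\ell\ell^{-14/5}P_{t_1}\big[c_1A(0)+c_2A(0)^2\big].$$
It is even and bounded by $2\ell\le L$. The remainder is at most
$$C\sigma_\ell\ell^{-14/5}L^{C\alpha}M^{-5/2}\le CL^{C\alpha}M^{-1/5}\sigma_LL^{-14/5}.$$
This proves (6.11), because $\alpha\ll\kappa$ and $L>L_0$.

For (6.10), the quadratic term in Lemma 6.6 is $\prec L^{2\alpha}M^{-2}$ by (6.8). So there is a number $|\lambda|\prec\ell^{-1/4}$ with
$$P_{L^2}(v_0-D_\ell\nabla\eta(0))=\lambda\,\Delta p_{t_3}*H_{t_1}(0)+O(L^{C\alpha}M^{-1/4}\sigma_LL^{-9/4}).$$
By (6.6) and (6.7), $\partial_sH_s=D\Delta H_s+O(\sigma_{\ell_0}\ell_0^{-9/4})$ for $s\in[t_1,L^2]$ and $|x|\le L^{1+2\delta}/4$. We also have $\int_0^{L^2}\|\Delta p_s\|_1ds\le C\log L$ and $|L^2-t_1-t_3|\le2\ell^2$. Duhamel's formula and (6.7) then give
$$|\Delta p_{t_3}*H_{t_1}(0)-\Delta H_{L^2}(0)|\prec L^\alpha M^{-2}\sigma_LL^{-2}+\sigma_{\ell_0}\ell_0^{-9/4}.$$
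Multiplied by $|\lambda|$, this is much smaller than $\sigma_LL^{-9/4}$. Since $\Delta H_{L^2}(0)=P_{L^2}\nabla\eta(0)$, (6.10) holds with $D_L=D_\ell+\lambda$. Finally $|\lambda|\le\ell^{-1/6}-L^{-1/6}$, which preserves the bound on $|D_L-1|$. ∎

### 6.6 Closing the induction

**Proposition 6.8.** *If $\varepsilon$ is small, (6.1) holds for all $t\ge1$.*

*Proof.* Since $\beta(t)\le8\varepsilon t$, (6.1) holds with $L_*=L_0^2$ for small $\varepsilon$. Suppose that it holds for some $L_*\ge L_0^2$, and let $L_*<L\le L_*^{1.1}$. Put $\ell=L^{0.6}$ and $L_1=L^{0.905}\le L_*/2$.

Let $\eta'=\eta+e_X$. Then $h'-h=\mathbf 1_{[X,\infty)}$. For $2L_1^2\le t\le L^2$ and $s=t-2\ell^2$, this gives
$$-\frac d{dt}\mathbb EX_t=\mathbb E\sum_x\big[P_{2\ell^2}v_x(\eta_s')-P_{2\ell^2}v_x(\eta_s)\big].\tag{6.12}$$

Apply Lemma 6.4(i) at scale $L_1$, from time $s-L_1^2$, around every site within distance $L^3$ of $X_0$. W.h.p. there is a density $\rho$ such that $\eta_s$ and $\eta'_s$ are $(\rho,\Lambda)$-flat, with $\Lambda\prec1$, within distance $L_1^{2/3}\gg\ell^{1+3\delta}$ of $X_s$.

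For this $\rho$, write $P_{\ell^2}v_0=\nabla f_\ell+E$. The gradient terms telescope in (6.12) and contribute zero. What remains is the sum of the increments of the translates of $P_{\ell^2}E$. By locality, only $O(\ell^{1+2\delta})$ translates matter.

For each of them, Lemma 6.4(ii) shows that both configurations evolve w.h.p. into $\mathbb F_\ell(\rho)$ in time $\ell^2$. So we may localize $E$ and truncate it at the bound (6.11). Lemma 6.5 with $k=1$ then bounds the increment by $C\ell^{4\alpha-14/5}$.

Hence (6.12) is $O(\ell^{-1.79})$, and
$$\beta(L^2)\le\beta(2L_1^2)+CL^2\ell^{-1.79}\le2L^{0.905}+CL^{0.926}\le L^{0.95}.$$
So (6.1) holds with $L_*^{1.1}$ in place of $L_*$. ∎

All the results of this section now hold at every scale.

### 6.7 Proof of Theorem 2.2 and Proposition 3.1

We first show that, for $L\le L'\le2L$ and $|\rho-\rho'|\le1/L$,
$$|D_L(\rho)-D_{L'}(\rho')|\le CL^{-1/5}.\tag{6.13}$$
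Say $\rho\le K/2$. Start from $\gamma^\rho$ with $\lceil\sigma_L\rceil$ extra particles spread evenly over $[0,L]$. This configuration is $(\rho,C)$-flat everywhere. Let $\bar m(x)$ be the mean density at time $t=8L^2$.

The function $\bar m-\rho\ge0$ has total mass $\lceil\sigma_L\rceil$, of which a negligible part lies outside $|x|\le L^{1+2\delta}/2$. So $\sigma_LL^{-2}\prec|\nabla\bar m(x)|$ for some $|x|\le L^{1+2\delta}$.

By Lemma 6.4(ii), at the times $t-L^2$ and $t-L'^2$ the configuration seen from $x$ lies w.h.p. in $\mathbb F_L(\rho)\cap\mathbb F_{L'}(\rho')$. By (6.10), $\mathbb Ev_x(\eta_t)$ therefore equals both $D_L(\rho)\nabla\bar m(x)$ and $D_{L'}(\rho')\nabla\bar m(x)$, up to $O(\sigma_LL^{-9/4})$. This proves (6.13).

Consequently $D=\lim_LD_L$ exists and satisfies $|D-D_L|\le CL^{-1/5}$. It takes values in $[\frac12,\frac32]$ and is Hölder continuous with exponent $1/5$. Put $\Phi(\rho)=\int_0^\rho D$.

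*Proof of Theorem 2.2.* Let $\eta$ be arbitrary, and write $t=L^2+\ell^2$ with $\ell=L^{0.65}$. Put $\rho=m_{L^2}(0)$. By Lemma 6.4(i), $\eta_{L^2}\in\mathbb F_\ell(\rho)$ w.h.p. So (6.10) gives
$$P_tv_0=D_\ell(\rho)\nabla m_t(0)+O(\ell^{-7/4}).$$
Lemmas 6.3 and 6.4(i) give $|m_t(0)-\rho|\prec\ell^{-1/2}$ and $|\nabla m_t(0)|\prec1/L$. Therefore
$$|P_tv_0-\nabla\Phi(m_t)(0)|\prec\ell^{-7/4}+L^{-1}\ell^{-1/10}\le2L^{-1.065}.$$
For small $\delta$ the left-hand side is thus $O(L^{-1.04})=O(t^{-1/2-1/50})$. ∎

*Proof of Proposition 3.1.* Part (a) is locality. Part (b) follows from Theorem 2.2 and Lemma 6.4(i). Part (c) is Lemma 6.2, with $k(x)=\mathbb P(X_t\le x<Y_t)$.

For (d), put $\rho=m_t(0)$. By (6.3) and (6.4) at scale $L^{1.01}$, w.h.p. $|h_t(y)-h_t(0)-\rho y|\prec L^{0.99}$ for $|y|\le L^{1+2\delta}$. By Lemma 6.3, both $m_{L^2}(0;\eta_t)$ and $m_{L'^2}(0;\eta_t)$ are then within $\prec L^{-0.01}$ of $\rho$. ∎

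## Appendix A. Uniqueness of weak solutions

We use the standard $H^{-1}$ argument, as in [9, Appendix A] and [16, Appendix 2]. Let $\rho,\rho'$ be weak solutions with the same boundary values. Put $\psi_j(u)=\sqrt2\sin(j\pi u)$ and
$$V(t)=\sum_{j\ge1}(j\pi)^{-2}\langle\rho_t-\rho_t',\psi_j\rangle^2 .$$
By (2.3) and Parseval's identity, $V$ is absolutely continuous. Since $\Phi'\ge\frac12$,
$$V'(t)=-2\langle\rho_t-\rho_t',\Phi(\rho_t)-\Phi(\rho_t')\rangle\le-\|\rho_t-\rho_t'\|_2^2\le-\pi^2V(t).$$
This gives uniqueness. Taking $\rho'=\bar\rho$ gives exponential convergence to $\bar\rho$, uniformly in the initial profile.
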